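\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\loc}{\operatorname{loc}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Hypercontractivity from the spectrum:\\
\footnotesize Approximate Perron--Frobenius decompositions for stripped walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that global hypercontractivity follows from the spectrum alone. Consider any reversible random walk whose large eigenvalues lie in a few narrow strips. We show that every non-expanding set is dense in an \emph{atom}, which is a nonnegative approximate eigenfunction inside which the walk mixes. We also show that global functions in the top eigenspaces satisfy a Bonami inequality for every $p<4$. No product structure or symmetry is assumed, and the bounds are independent of the size of the domain. For conjugation-invariant walks of an arbitrary finite group, the atoms can be replaced by orbits of subgroups. As applications, we obtain dimension-independent small-set expansion and Kruskal--Katona theorems for Grassmannian expanding posets, and a short proof of the Khot--Minzer--Safra theorem for matrices.
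\end{abstract}

\maketitle

\section{Introduction}

Random walks on high dimensional expanders (HDX) have a \emph{stripped} spectrum: their eigenvalues cluster around a few values, one for each degree \cite{KO,DDFH}. The same happens on the Grassmann scheme and, more generally, on the expanding posets of Dikstein, Dinur, Filmus and Harsha \cite{DDFH,GHKLZ}. This is the starting point of Fourier analysis on these domains.

The deeper parts of the theory need hypercontractivity, which says that functions in the top eigenspaces have bounded higher moments. On the domains above this fails for local functions, such as indicators of links. The remedy is \emph{global hypercontractivity}, which asserts that local functions are the only obstruction. It is known for product spaces \cite{KLLM,KLM}, for HDX \cite{GLL,BHKL,Hop1}, for the Grassmann and bilinear schemes \cite{KMS,EKL}, and for the symmetric and special linear groups \cite{FKLM,EvKL}. Each proof begins with an explicit list of local sets and an explicit description of the eigenspaces, and each is tailored to its domain.

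There is a reason to expect such tailoring. Eigenvalues carry $L^2$ information, whereas global hypercontractivity draws an $L^p$ conclusion from an $L^\infty$ hypothesis. Gur, Lifshitz and Liu \cite{GLL} identify this mismatch as the main obstacle on HDX. Gaitonde, Hopkins, Kaufman, Lovett and Zhang \cite{GHKLZ} prove stripping for all expanding posets, but their expansion bounds depend on the dimension. They ask whether some notion of locality always gives dimension-independent bounds, and conjecture that one does for sparse Grassmannians. This leads to the following question.

\begin{quote}
\begin{center}
\emph{Is a stripped spectrum enough for global hypercontractivity?}
\end{center}
\end{quote}

\subsection{Main results}

We show that it is. Throughout, a \emph{walk} is a Markov operator $T$ on a finite probability space $(V,\pi)$ that is self-adjoint and positive semidefinite. Down-up walks and noise operators are examples, and so is the square of any reversible Markov operator. For nonempty $A\subseteq V$, the probability of staying in $A$ is
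\[
\Stab(A)=\ip{1_A}{T1_A}/\pi(A).
\]
The local objects are defined by the walk itself.

\begin{defn}
A function $g\ge0$ with $\|g\|_2=1$ is an \emph{$(\epsilon,s)$-atom at $\lambda>0$} if
\[
\|\lambda^{-1}Tg-g\|_2\le\epsilon
\qquad\text{and}\qquad
\|\lambda^{-s}T^su-\ip{u}{g}g\|_2\le\epsilon\quad\text{for all }0\le u\le g.
\]
\end{defn}

The first condition says that $g$ is non-expanding. The second says that $g$ is irreducible: in $s$ steps, any part of $g$ spreads over all of $g$. The example to keep in mind is the normalised indicator of a link. Atoms are rigid, in that two atoms with the same parameters are either almost equal or almost orthogonal (Lemma \ref{lem:01}).

\begin{thm}\label{thm:structure}
Let $\eta\in(0,1]$, $r\ge1$, and let $\epsilon\colon(0,1]\to(0,1)$ be any function. There exist $w,\delta_0,s_0>0$ with the following property. Let $T$ be a walk whose eigenvalues in $[\eta/2,1]$ can be covered by $r$ intervals of length $w$, and let $\Stab(A)\ge\eta$. Then for some $\delta\ge\delta_0$, $s\le s_0$ and $\lambda\ge\eta$, there is an $(\epsilon(\delta),s)$-atom $g$ at $\lambda$ with
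\[
\|g1_A\|_2^2\ge\delta.
\]
\end{thm}

Thus $A$ has density at least $\delta$ with respect to the probability measure $g^2\pi$, and the error in the atom can be made negligible compared with $\delta$.

When the strips are separated, we get explicit bounds and a hypercontractive inequality. We say that $T$ is \emph{$(\Delta,w)$-stripped above $\theta$} if any two eigenvalues $\theta\le z'\le z$ satisfy either $z'/z\ge1-w$ or $z'/z\le1-\Delta$. For fixed $\epsilon$ and $s$, the \emph{local density} of a function $h\ge0$ is
\[
\loc_\eta(h)=\sup_{g,t}\ \min_{x:\,g(x)>0}T^th(x),
\]
where $t$ ranges over nonnegative integers and $g$ over $(\epsilon,s)$-atoms at values $\lambda\ge(1-\epsilon)\eta$. An empty supremum is $0$. So $\loc_\eta(1_A)$ is large when the walk is likely to reach $A$ from \emph{every} point of some atom. We call $f$ \emph{$(\eta,\delta)$-global} if $\loc_\eta(f^2)\le\delta^2$. We write $f^{\ge\theta}$ for the projection of $f$ to the eigenspaces with eigenvalue at least $\theta$. In what follows, $C$ is a large absolute constant.

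\begin{thm}\label{thm:main}
Let $\epsilon,\Delta\in(0,\frac14]$ and $\eta\in(0,1)$, and let $T$ be a walk that is $(\Delta,(\epsilon\Delta)^C)$-stripped above $\eta/2$. Let $s=O(\Delta^{-1}\log\frac1{\epsilon\Delta})$ be as in \eqref{eq:par}, and put
\[
\Lambda=\exp\Big(C\Delta^{-2}\log\tfrac1{\epsilon\Delta}\,\log^2\tfrac2\eta\Big).
\]
\begin{enumerate}
\item \emph{(Small-set expansion.)} If $\loc_\eta(1_A)<1/\Lambda$, then $\Stab(A)<\eta$.
\item \emph{(Fourier concentration.)} If $\eta=\theta^K$ with $K>1$, then every set $A$ satisfies
\[
\|1_A^{\ge\theta}\|_2^2\le\Lambda\,\loc_\eta(1_A)^{1-1/K}\,\pi(A).
\]
\item \emph{(Hypercontractivity.)} Let $2<p<4$ and $\eta=\theta^{4/(4-p)}$. If $f=f^{\ge\theta}$ is $(\eta,\delta)$-global, then
\[
\|f\|_p^p\le\frac{20\Lambda}{4-p}\,\delta^{p-2}\|f\|_2^2.
\]
\end{enumerate}
\end{thm}

In the presence of symmetry, locality becomes algebraic. Let a finite group $G$ act on $V$, let $\pi$ be uniform, and let $\mu$ be a conjugation-invariant probability measure on $G$. If $Tf(x)=\E_{y\sim\mu}f(yx)$ is a walk, we call it a \emph{normal walk}. An \emph{$\eta$-heavy orbit} is an orbit of a subgroup $H\le G$ with $\mu(H)\ge\eta$. Such an orbit clearly has $\Stab\ge\eta$. We prove a converse for all finite groups, with almost no loss in $\eta$.

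\begin{thm}\label{thm:groups}
Let $T$ be a normal walk, $\eta\in(0,1)$ and $\epsilon,\Delta\in(0,\frac14]$.
\begin{enumerate}
\item If $T$ has at most $r$ distinct eigenvalues in $[\eta/2,1]$, then every $A$ with $\Stab(A)\ge\eta$ has density at least $\delta(\eta,r,\epsilon)>0$ in a $(1-\epsilon)\eta$-heavy orbit.
\item If $T$ is $(\Delta,(\epsilon\eta\Delta)^C)$-stripped above $\eta/2$, then all three parts of Theorem \ref{thm:main} hold with
\[
\Lambda=\exp\Big(C\Delta^{-2}\log\tfrac1{\epsilon\eta\Delta}\,\log^2\tfrac2\eta\Big),
\]
and with $\loc_\eta(h)$ replaced by the largest average of $h$ over a $(1-\epsilon)\eta$-heavy orbit.
\end{enumerate}
\end{thm}

Some spectral assumption is necessary, even for abelian groups; see Section \ref{sec:example}.

\subsection{Applications}

The proofs and the definitions for the following two applications are in Section \ref{sec:apps}.

\subsubsection{Small-set expansion and Kruskal--Katona on expanding posets}

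The walks on every sufficiently strong expanding poset are stripped, so our theorems apply to them. For the Grassmannian ones, called $q$-eposets, the resulting bounds depend on neither the dimension nor the field.

\begin{cor}\label{cor:eposet}
Let $T$ be the down-up walk on level $k$ of a $\gamma$-$q$-eposet. Let $\epsilon\in(0,\frac14]$, $\eta\in(0,1)$ and $\gamma\le(\epsilon/4)^C\eta/(10k)$. Then Theorem \ref{thm:main} holds with $\Delta=\frac14$. In particular, if $\loc_\eta(1_A)<1/\Lambda$, then $\Stab(A)<\eta$, and the lower shadow of $A$ has measure greater than $\pi(A)/\eta$.
\end{cor}

This gives the dimension-independent bound sought in \cite{GHKLZ}, with a spectral notion of locality. We do not give a combinatorial description of the atoms of a general poset.

\subsubsection{The Khot--Minzer--Safra theorem}

Consider the walk on $\F_2^{n\times m}$ that adds $uv^{\top}$ for uniformly random $u,v$. A \emph{zoom of order $\ell$} is obtained by prescribing $Bv$ for at most $\ell$ vectors $v$, and $u^\top B$ for at most $\ell$ vectors $u$. A paragraph of linear algebra turns Theorem \ref{thm:groups} into the matrix form of the theorem behind the 2-to-2 games theorem \cite{KMS,BKS}.

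\begin{cor}\label{cor:kms}
If $A\subseteq\F_2^{n\times m}$ has $\Stab(A)\ge\eta$, then $A$ has density $\exp(-O(\log^3\frac2\eta))$ in a zoom of order $O(\log^2\frac2\eta)$.
\end{cor}

This statement is known, with better parameters \cite{EKL}. The point is that our proof needs no higher moments, and uses the Fourier expansion only to compute the eigenvalues and the measure of a subgroup.

\subsection{Techniques}

The extra information that takes us beyond $L^2$ is \emph{positivity}. The Perron--Frobenius theorem describes the top eigenspace of a nonnegative symmetric matrix: it is spanned by nonnegative functions with disjoint supports, one for each irreducible component. We show that a similar description holds near any non-expanding set, at an eigenvalue in the \emph{interior} of the spectrum. There are three steps.

\begin{itemize}
\item We run the walk from $A$. The Rayleigh quotient of $T^t1_A$ increases with $t$ and stays between $\eta$ and $1$, so it has a plateau. On the plateau, $f=T^t1_A$ is a nonnegative approximate eigenfunction, with some eigenvalue $\lambda$.
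\item We conjugate $T/\lambda$ by $f$. The resulting operator still has eigenvalues above $1$. However, it behaves like a Markov operator at most points, and positivity prevents functions supported on those points from seeing the larger eigenvalues.
\item The gap below $\lambda$ lets us correct any set with a small boundary to a nearby set with a much smaller one. This yields a decomposition into expanders with no dependence on $|V|$, and its parts are the atoms.
\end{itemize}

For a normal walk, the translates of an atom are atoms. Rigidity then shows that the group elements that nearly fix an atom form a subgroup, and this subgroup is heavy.

\subsection{Related work}

The greedy decomposition in the third step is due to Kun \cite{Kun}, who used it to decompose sofic approximations of property (T) groups into expanders. He works at the eigenvalue $1$ of a bounded-degree graph, and he too discards a small exceptional set and rounds by thresholding. We carry his argument to interior eigenvalues through a Doob transform. Finding small non-expanding sets from the decay of $\|T^tf\|_2$ is a familiar idea; see \cite{ABS}.

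Barak et al.\ \cite{BBHKSZ} showed that small-set expansion is equivalent to hypercontractivity of the top eigenspace. Our concern is with graphs where both fail, and with the structure of the failure. Gowers and Janzer \cite{GJ} studied this structure for abelian Cayley graphs, and Hopkins \cite{Hop2} recently obtained KKL theorems for simplicial complexes under weak expansion.

To our knowledge, there was no earlier theorem of this kind for general graphs or for general groups. On the particular domains listed above, the specialised proofs give better constants than ours, and reach $p=4$.

\subsection{Organisation}

Section \ref{sec:prelim} recalls the Doob transform and proves that atoms are rigid. Section \ref{sec:decomp} develops the approximate Perron--Frobenius decomposition. Section \ref{sec:main} proves Theorems \ref{thm:structure} and \ref{thm:main}, and Section \ref{sec:groups} proves Theorem \ref{thm:groups}. The applications are in Section \ref{sec:apps}.

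\section{Atoms and the Doob transform}\label{sec:prelim}

\subsection{Notation}

We assume that $\pi$ has full support, and write $\|\cdot\|$ for the $2$-norm. The \emph{spectral measure} of a nonzero function $h$ is the probability measure $\sigma$ on the eigenvalues for which $\int z^j\,d\sigma=\ip{h}{T^jh}/\|h\|^2$ for all $j\ge0$. Implied constants are absolute.

\subsection{The Doob transform}

Let $f>0$ with $\|f\|=1$, and let $\lambda>0$. Put
\[
\nu=f^2\pi,\qquad Qu=\frac{T(uf)}{\lambda f}.
\]
The map $u\mapsto uf$ is an isometry from $L^2(\nu)$ onto $L^2(\pi)$ that carries $Q$ to $T/\lambda$. Hence $Q$ is self-adjoint and positive semidefinite on $L^2(\nu)$, with the same eigenvalues as $T/\lambda$. Its entries are nonnegative, but it need not be Markov.

The weights $W(x,y)=\nu(x)Q(x,y)$ are symmetric. We define the boundary of a set and the energy of a function by
\[
\partial S=\sum_{x\in S,\,y\notin S}W(x,y),\qquad
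\mathcal E(u)=\frac12\sum_{x,y}W(x,y)\big(u(x)-u(y)\big)^2=\ip{u^2}{Q1}_\nu-\ip{u}{Qu}_\nu .
\]

\subsection{Rigidity of atoms}

\begin{lem}\label{lem:01}
Let $g,g'$ be $(\epsilon,s)$-atoms at the same $\lambda$, with $\epsilon\le\frac1{48}$. If $\|g-g'\|\le\frac12$, then $\|g-g'\|\le12\epsilon$. Otherwise $\ip{g}{g'}\le18\epsilon$.
\end{lem}

\begin{proof}
Let $u=\min(g,g')$, $c=\ip ug$ and $c'=\ip u{g'}$. Both $cg$ and $c'g'$ are within $\epsilon$ of $\lambda^{-s}T^su$, so $\|cg-c'g'\|\le2\epsilon$. It follows that $|c-c'|\le2\epsilon$ and $c\|g-g'\|\le4\epsilon$. Moreover $gg'\le u(g+g')$, so $\ip g{g'}\le2c+2\epsilon$.

If $\|g-g'\|\le\frac12$, then $\ip g{g'}\ge\frac78$. Hence $c\ge\frac13$, and $\|g-g'\|\le12\epsilon$. Otherwise $c\le8\epsilon$, and $\ip g{g'}\le18\epsilon$.
\end{proof}

\section{Approximate Perron--Frobenius decompositions}\label{sec:decomp}

Fix $\epsilon,\Delta\in(0,\frac14]$ and a large absolute constant $C_0$, and set
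\begin{equation}\label{eq:par}
s=\Big\lceil C_0\Delta^{-1}\log\tfrac1{\epsilon\Delta}\Big\rceil,\qquad\xi=(\epsilon\Delta)^{C_0}.
\end{equation}

\begin{prop}\label{prop:decomp}
Let $T$ be a walk, $\lambda>0$, and $f\ge0$ with $\|f\|=1$. Suppose that
\begin{enumerate}
\item[(i)] $T$ has no eigenvalue in the interval $((1-\Delta)\lambda,(1-\xi)\lambda)$;
\item[(ii)] $\|\lambda^{-j}T^jf-f\|\le\xi$ for $1\le j\le2s+2$.
\end{enumerate}
Let $X\subseteq V$ contain the zeros of $f$ and satisfy $\|f1_X\|\le\xi$. Then there are disjoint nonempty sets $P_1,\dots,P_m\subseteq V\setminus X$ with $\sum_i\|f1_{P_i}\|^2\ge1-\epsilon$, such that each $f1_{P_i}/\|f1_{P_i}\|$ is an $(\epsilon,s)$-atom at $\lambda$.
\end{prop}

The rest of the section is devoted to the proof. We treat the case $f>0$, allowing $2\xi$ in place of $\xi$ in (ii) and in the bound on $\|f1_X\|$. The general case follows by applying this case to $(f+\kappa)/\|f+\kappa\|$ and letting $\kappa\to0$ along a sequence for which the sets $P_i$ do not change.

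Let $Q$ be the Doob transform. Until the end of the section, norms and inner products are those of $L^2(\nu)$. Put
\[
\alpha=\sqrt\xi,\qquad\beta=(1-\Delta)^s+3\alpha^{1/4},\qquad\phi=\Delta^2/500.
\]
Then $\beta\le4(\epsilon\Delta)^{C_0/8}$. By taking $C_0$ large, we may assume that $\beta\le\phi$ and that $s\alpha/\beta$ is smaller than any given absolute constant.

\subsection{The points at which $Q$ is almost Markov}

Define
\[
e=\sum_{j=1}^{2s+2}|Q^j1-1|,\qquad Y=\{x\notin X:\ e(x)+Q^se(x)\le\alpha\}.
\]
By (ii), $\|e\|=O(s\xi)$ and $\|Q^s1\|\le2$. Hence $\ip1{e+Q^se}=\ip{1+Q^s1}{e}=O(s\xi)$. Markov's inequality gives $\nu(V\setminus Y)=O(s\alpha)$. Also $\partial Y\le\ip{1_{V\setminus Y}}{Q1}\le\nu(V\setminus Y)+2\xi$. Therefore
\begin{equation}\label{eq:Y}
\nu(V\setminus Y)\le\beta,\qquad\partial Y\le\beta.
\end{equation}

For $0\le v\le1_Y$, write $|v|=\ip1v$. Since $Q$ has nonnegative entries,
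\begin{equation}\label{eq:mom}
\ip v{Q^jv}\le\ip v{Q^j1}\le(1+\alpha)|v|\qquad(0\le j\le2s+2).
\end{equation}
This inequality is what neutralises the eigenvalues of $Q$ above $1$.

\begin{lem}\label{lem:smooth}
Let $0\le v\le1_Y$ and $u=\min(Q^sv,1)$. Then
\[
\|Q^sv-u\|^2\le\alpha|v|,\qquad\ip{u^2}{Q1}\le2|v|,\qquad\mathcal E(u)\le\beta^2|v|.
\]
\end{lem}

\begin{proof}
By the definition of $Y$, we have $\ip{Q^sv}{e}=\ip v{Q^se}\le\alpha|v|$. The function $Q^sv-u=(Q^sv-1)_+$ is at most $Q^sv$, and it is also at most $(Q^s1-1)_+\le e$. This gives the first bound.

Since $Q1\le1+e$ and $u^2\le u\le Q^sv$, we have
\[
\ip{u^2}{Q1}\le\|u\|^2+\ip{Q^sv}{e}\le\ip v{Q^{2s}v}+\alpha|v|.
\]
With \eqref{eq:mom}, this gives the second bound.

Since $Q$ is positive semidefinite, the first bound and \eqref{eq:mom} yield
\[
\ip u{Qu}\ge\ip{Q^sv}{Q^{s+1}v}-2\ip{Q^sv-u}{Q^{s+1}v}\ge\ip v{Q^{2s+1}v}-3\sqrt\alpha\,|v|.
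\]
Subtracting the last two displays,
\[
\mathcal E(u)\le\ip v{Q^{2s}(1-Q)v}+4\sqrt\alpha\,|v|.
\]
By (i), each eigenvalue $z$ of $Q$ satisfies $z^{2s}(1-z)\le(1-\Delta)^{2s}+\xi$. As $\|v\|^2\le|v|$, the third bound follows.
\end{proof}

\begin{lem}\label{lem:stable}
For $S\subseteq Y$ and $1\le j\le s$, we have
\[
\|Q^j1_S-1_S\|^2\le\Delta^{-2}\big(4\,\partial S+\beta\nu(S)\big).
\]
\end{lem}

\begin{proof}
We may assume that $S\ne\varnothing$. Let $\sigma$ be the spectral measure of $1_S$ for $Q$, and let $\kappa=\partial S/\nu(S)$. Since $\ip{1_S}{Q1_S}=\ip{1_S}{Q1}-\partial S$, we have $\int z\,d\sigma\ge1-\alpha-\kappa$. With \eqref{eq:mom}, this gives $\int(1-z)^2d\sigma\le3\alpha+2\kappa$. Hence $\sigma([0,1-\Delta])\le\Delta^{-2}(3\alpha+2\kappa)$.

By (i), the rest of $\sigma$ lies in $[1-\xi,\infty)$, so
\[
\int z^jd\sigma\ge1-s\xi-\Delta^{-2}(3\alpha+2\kappa).
\]
Using \eqref{eq:mom} once more,
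\[
\int(z^j-1)^2d\sigma\le\alpha+2s\xi+\Delta^{-2}(6\alpha+4\kappa)\le\Delta^{-2}(4\kappa+\beta).\qedhere
\]
\end{proof}

\subsection{Correcting a set with a small boundary}

\begin{lem}\label{lem:round}
Let $S\subseteq Y$ satisfy $\partial S\le\phi\,\nu(S)$. Then there is $S'\subseteq V$ with $\nu(S\triangle S')\le\nu(S)/10$ and $\partial S'\le6\beta\,\nu(S)$.
\end{lem}

\begin{proof}
Let $u=\min(Q^s1_S,1)$ and $S_\tau=\{u^2>\tau\}$. By Cauchy--Schwarz and Lemma \ref{lem:smooth},
\[
\int_0^1\partial S_\tau\,d\tau=\frac12\sum_{x,y}W(x,y)\,|u(x)^2-u(y)^2|
\le\sqrt{\mathcal E(u)}\sqrt{2\ip{u^2}{Q1}}\le2\beta\,\nu(S).
\]
So some $\tau\in[\frac19,\frac49]$ has $\partial S_\tau\le6\beta\,\nu(S)$. On $S\triangle S_\tau$ we have $|Q^s1_S-1_S|\ge\frac13$. Lemma \ref{lem:stable} now gives
\[
\nu(S\triangle S_\tau)\le9\Delta^{-2}(4\phi+\beta)\,\nu(S)\le\nu(S)/10.\qedhere
\]
\end{proof}

\subsection{Decomposing into expanders}

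We now follow Kun \cite{Kun}. Start with $U_0=Y$. As long as $U_{i-1}$ contains a nonempty set $S$ with $\partial S\le\phi\,\nu(S)$, let $S_i$ be such a set of least measure. Let $S_i'$ be given by Lemma \ref{lem:round}, and put
\[
P_i=S_i'\cap U_{i-1},\qquad U_i=U_{i-1}\setminus P_i.
\]
Then $0.9\,\nu(S_i)\le\nu(P_i)\le1.1\,\nu(S_i)$. In particular the process terminates, leaving a set $U$ with $\partial U\ge\phi\,\nu(U)$. By the minimality of $S_i$,
\begin{equation}\label{eq:exp}
\partial R\ge\phi\,\nu(R)\qquad\text{for all }R\subseteq P_i\text{ with }\nu(R)\le\nu(P_i)/2.
\end{equation}

Consider the partition of $V$ into the sets $P_i$, $U$ and $V\setminus Y$. Any two points in different parts are separated by $Y$ or by one of the sets $S_i'$. By \eqref{eq:Y},
\[
\partial U+\sum_i\partial P_i\le2\,\partial Y+2\sum_i\partial S_i'\le2\beta+\frac{12\beta}{0.9}\le16\beta.
\]
Hence $\nu(U)\le16\beta/\phi$. Call $P_i$ \emph{good} if $\partial P_i\le\sqrt\beta\,\nu(P_i)$. The good parts have total measure at least
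\[
1-\beta-16\beta/\phi-16\sqrt\beta\ge1-\epsilon.
\]
Since $\nu(P_i)$ is the squared $L^2(\pi)$-norm of $f1_{P_i}$, the following claim completes the proof of Proposition \ref{prop:decomp}.

\begin{claim}
If $P$ is a good part, then $f1_P/\sqrt{\nu(P)}$ is an $(\epsilon,s)$-atom at $\lambda$.
\end{claim}

\begin{proof}
Let $p=\nu(P)$. In terms of $Q$, we must show that $\|Q1_P-1_P\|\le\epsilon\sqrt p$, and that
\[
\Big\|Q^sv-\frac{|v|}{p}1_P\Big\|\le\epsilon\sqrt p\qquad\text{for all }0\le v\le1_P.
\]
Put $\rho=\beta^{1/4}/\Delta$. Lemma \ref{lem:stable} gives
\begin{equation}\label{eq:P}
\|Q^j1_P-1_P\|\le3\rho\sqrt p\qquad(1\le j\le s).
\end{equation}
This proves the first inequality. As $0\le Q^sv\le Q^s1_P$, it also shows that $\|1_{V\setminus P}Q^sv\|\le3\rho\sqrt p$.

To control $Q^sv$ inside $P$, let $u=\min(Q^sv,1)$, and let $c\in[0,1]$ be a $\nu$-median of $u$ on $P$. Let $R_\tau=P\cap\{u>\tau\}$ for $\tau\ge c$, and $R_\tau=P\cap\{u\le\tau\}$ for $\tau<c$. Each $R_\tau$ has measure at most $p/2$, so \eqref{eq:exp} gives
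\[
\phi\,\nu(R_\tau)\le\sum_{x\in R_\tau,\ y\in P\setminus R_\tau}W(x,y)+\partial P.
\]
Integrate over $\tau\in[0,1]$. By Cauchy--Schwarz, Lemma \ref{lem:smooth} and \eqref{eq:mom},
\[
\phi\int_P|u-c|\,d\nu\le\frac12\sum_{x,y\in P}W(x,y)\,|u(x)-u(y)|+\partial P
\le\sqrt{\mathcal E(u)\,p}+\sqrt\beta\,p\le2\sqrt\beta\,p.
\]
Since $|u-c|\le1$, we obtain $\|1_P(u-c)\|=O(\rho\sqrt p)$. Together with $\|Q^sv-u\|\le\sqrt{\alpha p}$ and the bound outside $P$, this gives
\[
\|Q^sv-c1_P\|=O(\rho\sqrt p).
\]
The same bound holds for the best choice of constant, which is $c^*=\ip{Q^sv}{1_P}/p$. Finally, by \eqref{eq:P},
\[
\Big|c^*-\frac{|v|}p\Big|=\frac{|\ip v{Q^s1_P-1_P}|}{p}\le3\rho.
\]
The total error is $O(\rho\sqrt p)$, which is at most $\epsilon\sqrt p$ when $C_0$ is large.
\end{proof}

\section{Proving hypercontractivity for stripped walks}\label{sec:main}

For a nonempty set $A$, let $\sigma$ be the spectral measure of $1_A$, and put
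\[
M(j)=\int z^j\,d\sigma,\qquad f_t=T^t1_A/\|T^t1_A\|.
\]
Thus $M(1)=\Stab(A)$. When this is positive, $f_t$ is well defined and has spectral measure $z^{2t}\sigma/M(2t)$. We apply Proposition \ref{prop:decomp} to $f_t$ for a suitable $t$.

\subsection{Non-expanding sets are dense in atoms}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
Suppose that for each $n$ there is a counterexample $(T_n,A_n)$ with $w=\delta_0=1/n$ and $s_0=n$. Pass to a subsequence along which the $r$ intervals converge to the points of a finite set $\Sigma$, and the spectral measures of $1_{A_n}$ converge weakly to some $\sigma$.

The measure $\sigma$ is supported on $\Sigma\cup[0,\eta/2]$ and has mean at least $\eta$. So the largest point $\lambda$ of its support is at least $\eta$, lies in $\Sigma$, and has mass $m>0$. Choose $\Delta\le\frac14$ such that $\Sigma$ misses $[(1-\Delta)\lambda,\lambda)$. Put $\delta=m/4$ and $\epsilon'=\min(\epsilon(\delta),\delta)$, and let $s,\xi$ be given by \eqref{eq:par} for $\epsilon'$ and $\Delta$.

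Let $M(j)$ denote the moments of $\sigma$. As $t\to\infty$, the measure $z^{2t}\sigma/M(2t)$ concentrates at $\lambda$, and $M(t)^2/M(2t)\to m$. Fix a large $t$, and then take $n$ large. For the pair $(T,A)=(T_n,A_n)$, the function $f_t$ then satisfies (i) and (ii), and
\[
\|f_t1_A\|^2\ge\ip{f_t}{1_A}^2/\pi(A)\ge m/2.
\]
Apply Proposition \ref{prop:decomp}, with $X$ the zero set of $f_t$. It gives $\sum_i\|f_t1_{P_i\cap A}\|^2\ge m/2-\epsilon'\ge\delta$, while $\sum_i\|f_t1_{P_i}\|^2\le1$. So one of the atoms $g$ has $\|g1_A\|^2\ge\delta$. This is a contradiction for large $n$.
\end{proof}

\subsection{Finding a plateau}

For Theorem \ref{thm:main}, we replace compactness by a pigeonhole argument.

\begin{prop}\label{prop:plateau}
Under the hypotheses of Theorem \ref{thm:main}, suppose that $M(k)\ge\eta^k$ for some $k\ge1$. Then $\loc_\eta(1_A)\ge\eta^{k-1}/\Lambda$.
\end{prop}

\begin{proof}
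Let $w=(\epsilon\Delta)^C$. We take $C\ge3C_0$, so that $w\le\xi^3$. By Cauchy--Schwarz, the ratios $R(j)=M(j+1)/M(j)$ are nondecreasing, and they are at most $1$. Hence $R(j)\ge\eta$ and $M(j)\ge\eta^j$ for all $j\ge k$.

Choose a multiple $L$ of $6$, with $L=O(\Delta^{-1}\log\frac1{\epsilon\Delta})$, such that
\[
L/3\ge4s+4\qquad\text{and}\qquad\zeta:=2(1+\Delta/5)^{-L/3}\le\xi^2/8.
\]
Starting from the first even integer that is at least $k$, consider consecutive blocks of length $L$. Since $R$ stays in $[\eta,1]$, there is an even $\ell$ with
\[
k\le\ell\le k+O\big(L\Delta^{-1}\log\tfrac2\eta\big)\qquad\text{and}\qquad R(\ell+L)\le(1+\Delta/10)R(\ell).
\]
Put $a=(1-\Delta/5)R(\ell)$ and $b=(1+\Delta/5)R(\ell+L)$. Then $a\ge\eta/2$ and $a/b>1-\Delta$. As $T$ is stripped, any two eigenvalues in $[a,b]$ have ratio at least $1-w$.

For $L/3\le i\le2L/3$, the monotonicity of $R$ gives
\begin{align*}
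\int_{z<a}z^{\ell+i}\,d\sigma&\le a^iM(\ell)\le(1-\Delta/5)^iM(\ell+i),\\
\int_{z>b}z^{\ell+i}\,d\sigma&\le b^{-(L-i)}M(\ell+L)\le(1+\Delta/5)^{-(L-i)}M(\ell+i).
\end{align*}
So $[a,b]$ contributes at least a $1-\zeta$ fraction of $M(\ell+i)$. Let $\lambda$ be the largest eigenvalue in $[a,b]$, and let $2t=\ell+L/3$. Since all the eigenvalues in $[a,b]$ lie in $[(1-w)\lambda,\lambda]$, the numbers $m_j=M(2t+j)/(\lambda^jM(2t))$ satisfy
\[
(1-w)^j(1-\zeta)\le m_j\le(1-\zeta)^{-1}\qquad(0\le j\le L/3).
\]
For $j\le2s+2$, it follows that
\[
\|\lambda^{-j}T^jf_t-f_t\|^2=m_{2j}-2m_j+1\le4\zeta+2jw\le\xi^2,
\]
which is (ii). Moreover $\lambda=R(2t)/m_1\ge(1-\epsilon)\eta$. In particular $(1-\Delta)\lambda\ge\eta/2$, so (i) follows from stripping.

Let $X=\{T^t1_A\le\xi^2M(2t)\}$. Since $\E\,T^t1_A=\pi(A)$ and $\|T^t1_A\|^2=M(2t)\pi(A)$, we have $\|f_t1_X\|^2\le\xi^2$. Proposition \ref{prop:decomp} provides an $(\epsilon,s)$-atom at $\lambda$ supported outside $X$. On its support,
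\[
T^t1_A>\xi^2\eta^{2t}\ge\eta^{k-1}/\Lambda,
\]
because $2t-k=O(\Delta^{-2}\log\frac1{\epsilon\Delta}\log\frac2\eta)$.
\end{proof}

\subsection{From small-set expansion to hypercontractivity}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (1) is the case $k=1$ of Proposition \ref{prop:plateau}.

For part (2), take any $a>\loc_\eta(1_A)$. It suffices to prove that
\[
\|1_A^{\ge\theta}\|^2\le(\Lambda a)^{1-1/K}\pi(A).
\]
This is trivial if $\Lambda a>1$. Otherwise let $k\ge1$ be the integer with $\eta^k<\Lambda a\le\eta^{k-1}$. By Proposition \ref{prop:plateau}, $M(k)<\eta^k$. As $T$ is positive semidefinite,
\[
\frac{\|1_A^{\ge\theta}\|^2}{\pi(A)}\le\frac{M(k)}{\theta^k}\le\eta^{k(1-1/K)}\le(\Lambda a)^{1-1/K}.
\]

For part (3), we may rescale so that $\delta=1$. Let $K=4/(4-p)$, and let $A=\{f>\tau\}$ for some $\tau\ge1$. The local density is monotone and homogeneous, so $\loc_\eta(1_A)\le\tau^{-2}$. By part (2),
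\[
\tau\pi(A)\le\ip f{1_A}=\ip f{1_A^{\ge\theta}}\le\|f\|\big(\Lambda\tau^{-2+2/K}\pi(A)\big)^{1/2}.
\]
The same argument applies to $-f$. Hence $\pi(|f|>\tau)\le2\Lambda\tau^{-4+2/K}\|f\|^2$. Now $|f|^p\le f^2+(|f|^p-1)_+$ and $4-2/K-p=(4-p)/2$, so
\[
\|f\|_p^p\le\|f\|^2+\int_1^\infty p\tau^{p-1}\pi(|f|>\tau)\,d\tau\le\Big(1+\frac{16\Lambda}{4-p}\Big)\|f\|^2.\qedhere
\]
\end{proof}

\section{Atoms of normal walks}\label{sec:groups}

Let $T$ be a normal walk. For $a\in G$, write $u_a(x)=u(ax)$. Since $\mu$ is conjugation-invariant, $T(u_a)=(Tu)_a$. So every translate of an atom is an atom with the same parameters.

\subsection{The stabiliser of an atom}

\begin{lem}\label{lem:H}
Let $\epsilon\le\frac14$ and $\epsilon'\le\epsilon\eta/20$. Let $g$ be an $(\epsilon',s)$-atom at some $\lambda\ge(1-\epsilon')\eta$. Then
\[
H=\{a\in G:\|g_a-g\|\le12\epsilon'\}
\]
is a subgroup, and $\mu(H)\ge(1-\epsilon)\eta$.
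\end{lem}

\begin{proof}
If $a,b\in H$, then $\|g_{ab}-g\|\le24\epsilon'\le\frac12$, so $ab\in H$ by Lemma \ref{lem:01}. As $G$ is finite, $H$ is a subgroup. The same lemma gives $\ip g{g_a}\le18\epsilon'$ for $a\notin H$. Therefore
\[
(1-2\epsilon')\eta\le\ip g{Tg}=\E_{y\sim\mu}\ip g{g_y}\le\mu(H)+18\epsilon',
\]
and $\mu(H)\ge\eta-20\epsilon'\ge(1-\epsilon)\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:groups}]
For part (1), apply Theorem \ref{thm:structure} with the error function $\delta\mapsto\min(\epsilon\eta/20,\sqrt\delta/24)$. Let $g$ be the resulting atom, and let $H$ be as in Lemma \ref{lem:H}. The average $\bar g=\E_{a\in H}\,g_a$ satisfies $\|\bar g\|\le1$ and $\|\bar g-g\|\le\sqrt\delta/2$. Hence $\|\bar g1_A\|^2\ge\delta/4$. Since $\bar g$ is constant on the orbits of $H$, one of these orbits meets $A$ in density at least $\delta/4$.

For part (2), apply Theorem \ref{thm:main} with $\epsilon'=\epsilon\eta/20$ in place of $\epsilon$. After enlarging $C$, it suffices to show that for every $h\ge0$, the local density $\loc_\eta(h)$ is at most twice the largest average of $h$ over a $(1-\epsilon)\eta$-heavy orbit.

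Suppose then that $T^th\ge\kappa$ on the support $P$ of an atom $g$, and let $H$ be as in Lemma \ref{lem:H}. For each $a\in H$,
\[
\sum_{x:\,ax\notin P}g(x)^2\pi(x)\le\|g-g_a\|^2\le\tfrac12.
\]
Averaging over $a$, we find an orbit $O$ of $H$ at least half of whose points lie in $P$. Thus
\[
\frac\kappa2\le\E_{x\in O}\,T^th(x)=\E_{y\sim\mu^{*t}}\,\E_{x\in yO}\,h(x).
\]
So $h$ has average at least $\kappa/2$ on some set $yO$. This set is an orbit of $yHy^{-1}$, and $\mu(yHy^{-1})=\mu(H)$.
\end{proof}

\subsection{The spectral assumption cannot be dropped}\label{sec:example}

Fix $t\ge2$ and let $n\to\infty$. Let $\F_2^n$ act on itself, let $\mu$ flip each coordinate independently with probability $t^{-2}$, and let
\[
A=\Big\{x:\sum_i(-1)^{x_i}\ge t\sqrt n\Big\}.
\]
By the central limit theorem, $\Stab(A)$ tends to $\Pr[Z'\ge t\mid Z\ge t]$, where $Z,Z'$ are standard Gaussians with correlation $1-2t^{-2}$. This is at least $\Pr[Z\ge\sqrt2]>\frac1{20}$.

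On the other hand, a subgroup of codimension $k$ has $\mu$-measure at most $(1-t^{-2})^k$. So subgroups of measure at least $\frac1{40}$ have codimension $O(t^2)$. The nontrivial Fourier coefficients of $1_A$ are $O(n^{-1/2})$, so $A$ has density $\pi(A)+o(1)$ in every coset of such a subgroup. This is arbitrarily small for large $t$. Here the eigenvalues are the powers of $1-2t^{-2}$, which fill $[0,1]$ as $t$ grows.

\section{Applications}\label{sec:apps}

\subsection{Expanding posets}

We use the definition of \cite{DDFH,GHKLZ}. A measured graded poset has levels $X(0),\dots,X(k)$, where $X(0)$ is a single point. It comes with averaging operators $U_i\colon L^2(X(i))\to L^2(X(i+1))$ and their adjoints $D_{i+1}$. It is a \emph{$\gamma$-eposet} if there are $\kappa_i\in[0,1]$ with
\[
\|D_{i+1}U_i-(1-\kappa_i)I-\kappa_iU_{i-1}D_i\|\le\gamma\qquad(1\le i<k).
\]
A \emph{$\gamma$-$q$-eposet} is a downward-closed family of subspaces of $\F_q^n$ that satisfies this with $\kappa_i=q(q^i-1)/(q^{i+1}-1)$. The down-up walk on level $k$ is $T=U_{k-1}D_k$.

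\begin{proof}[Proof of Corollary \ref{cor:eposet}]
We first recall why $T$ is stripped. The operators $U_iD_{i+1}$ and $D_{i+1}U_i$ have the same nonzero eigenvalues, and the spectrum of $U_0D_1$ is contained in $\{0,1\}$. By Weyl's inequality and induction on $i$, every eigenvalue of $T$ is within $k\gamma$ of one of the numbers
\[
\frac{q^{k-j}-1}{q^k-1}\qquad(0\le j\le k).
\]
Each of these is at most half of the preceding one. Put $w=(\epsilon/4)^C$. Since $k\gamma\le w\eta/10$, the walk is $(\frac14,w)$-stripped above $\eta/2$, and Theorem \ref{thm:main} applies.

The function $D_k1_A$ has mean $\pi(A)$ and is supported on the lower shadow of $A$. If the shadow has measure $m$, then Cauchy--Schwarz gives
\[
\pi(A)^2\le m\,\|D_k1_A\|^2=m\,\Stab(A)\,\pi(A).
\]
Thus $\Stab(A)<\eta$ implies $m>\pi(A)/\eta$.
\end{proof}

For a general $\gamma$-eposet, the same induction places the spectrum within $k\gamma$ of $k+1$ points. So Theorem \ref{thm:structure} applies once $k\gamma$ is small, and the resulting density depends on the poset only through the number of these points above $\eta/4$.

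\subsection{The Khot--Minzer--Safra theorem}

\begin{proof}[Proof of Corollary \ref{cor:kms}]
We may assume that $\eta<1$. The character indexed by a matrix $X$ has eigenvalue $\E_{u,v}(-1)^{u^\top Xv}=2^{-\rank X}$. So Theorem \ref{thm:groups}(2) applies with $\epsilon=\Delta=\frac14$. It gives a subspace $H$ with $\mu(H)\ge\eta/2$, and a coset of $H$ in which $A$ has density $\delta=\exp(-O(\log^3\frac2\eta))$.

The annihilator $\mathcal X$ of $H$ satisfies
\[
\E_{X\in\mathcal X}\,2^{-\rank X}=\mu(H)\ge\eta/2.
\]
Call $X\in\mathcal X$ \emph{small} if $\rank X\le\log_2(4/\eta)$. At least an $\eta/4$ fraction of $\mathcal X$ is small, so the span of the small matrices has index at most $4/\eta$ in $\mathcal X$.

For as long as possible, choose a small $X_j$ and vectors $u_j,v_j$ such that
\[
u_j^\top X_jv_j=1,\qquad u_j^\top X_i=0\ \text{ and }\ X_iv_j=0\quad\text{for all }i<j.
\]
Suppose that we make $k$ choices. A uniform element of $\mathcal X$ can be written as $X=X_0+\sum_ic_iX_i$, with $X_0\in\mathcal X$ and $c_i\in\F_2$ uniform and independent. Let $N_i=(u_j^\top Xv_l)_{i\le j,l\le k}$. This matrix does not depend on $c_1,\dots,c_{i-1}$, and $c_i$ changes only its $(i,i)$ entry.

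When a row and a column are added to a matrix, the rank stays the same for at most one value of the new corner entry. Revealing $c_k,\dots,c_1$ in turn, we obtain
\[
\eta/2\le\E\,2^{-\rank N_1}\le(3/4)^k.
\]
Hence $k=O(\log\frac2\eta)$.

When the process stops, put $U=\bigcap_i\ker X_i^\top$ and $U'=\bigcap_i\ker X_i$. These spaces have codimension $O(\log^2\frac2\eta)$, and every small matrix annihilates $Z=U\otimes U'$. Therefore $H\cap Z$ has index at most $4/\eta$ in $Z$. Some coset of $H\cap Z$ meets $A$ in density at least $\delta$, so some coset of $Z$ meets $A$ in density at least $\delta\eta/4$. The cosets of $Z$ are zooms of the required order.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABS} S. Arora, B. Barak and D. Steurer. Subexponential algorithms for unique games and related problems. \emph{J. ACM} 62(5), 2015.

\bibitem{BHKL} M. Bafna, M. Hopkins, T. Kaufman and S. Lovett. Hypercontractivity on high dimensional expanders. \emph{STOC}, 2022. arXiv:2111.09444.

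\bibitem{BBHKSZ} B. Barak, F. Brand\~ao, A. Harrow, J. Kelner, D. Steurer and Y. Zhou. Hypercontractivity, sum-of-squares proofs, and their applications. \emph{STOC}, 2012.

\bibitem{BKS} B. Barak, P. Kothari and D. Steurer. Small-set expansion in shortcode graph and the 2-to-2 conjecture. \emph{ITCS}, 2019.

\bibitem{DDFH} Y. Dikstein, I. Dinur, Y. Filmus and P. Harsha. Boolean function analysis on high-dimensional expanders. \emph{RANDOM}, 2018.

\bibitem{EKL} D. Ellis, G. Kindler and N. Lifshitz. An analogue of Bonami's lemma for functions on spaces of linear maps, and 2-2 games. \emph{STOC}, 2023. arXiv:2209.04243.

\bibitem{EvKL} S. Evra, G. Kindler and N. Lifshitz. Polynomial Bogolyubov for special linear groups via tensor rank. Preprint, 2024.

\bibitem{FKLM} Y. Filmus, G. Kindler, N. Lifshitz and D. Minzer. Hypercontractivity on the symmetric group. arXiv:2009.05503.

\bibitem{GHKLZ} J. Gaitonde, M. Hopkins, T. Kaufman, S. Lovett and R. Zhang. Eigenstripping, spectral decay, and edge-expansion on posets. arXiv:2205.00644.

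\bibitem{GJ} W. T. Gowers and O. Janzer. Subsets of Cayley graphs that induce many edges. arXiv:1809.10938.

\bibitem{GLL} T. Gur, N. Lifshitz and S. Liu. Hypercontractivity on high dimensional expanders. \emph{STOC}, 2022. arXiv:2111.09375.

\bibitem{Hop1} M. Hopkins. Hypercontractivity on HDX II: symmetrization and $q$-norms. arXiv:2408.16687.

\bibitem{Hop2} M. Hopkins. Toward a KKL theorem for any HDX. arXiv:2606.29449.

\bibitem{KO} T. Kaufman and I. Oppenheim. High order random walks: beyond spectral gap. \emph{Combinatorica} 40, 2020.

\bibitem{KLLM} P. Keevash, N. Lifshitz, E. Long and D. Minzer. Hypercontractivity for global functions and sharp thresholds. arXiv:1906.05568.

\bibitem{KLM} N. Keller, N. Lifshitz and O. Marcus. Sharp hypercontractivity for global functions. arXiv:2307.01356.

\bibitem{KMS} S. Khot, D. Minzer and M. Safra. Pseudorandom sets in Grassmann graph have near-perfect expansion. \emph{Ann. of Math.} 198, 2023.

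\bibitem{Kun} G. Kun. On sofic approximations of Property (T) groups. arXiv:1606.04471.

\end{thebibliography}

\end{document}
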